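\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Mizohata-Takeuchi estimates and decoupling without curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On balls of radius $R$, the Mizohata-Takeuchi inequality is known to fail by a power of $R$. We show that it holds with the loss $R^{(n-1)/(n+1)+\ep}$ for every smooth convex hypersurface in $\R^n$, however flat, and for every smooth surface in $\R^3$. This bound was known for convex hypersurfaces of nonvanishing curvature and for the hyperbolic paraboloid in $\R^3$. The main step extends the Bourgain-Demeter decoupling theorems to all smooth hypersurfaces in all dimensions, in the full range $2\le p\le 2(n+1)/(n-1)$. We obtain $\ell^p$ decoupling in general and $\ell^2$ decoupling in the convex case.
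\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ is a compact subset of a $C^\infty$ hypersurface in $\R^n$, $n\ge2$, and $\sigma$ is a measure on $S$ with bounded density relative to surface measure. We call $S$ \emph{convex} if, near each point of $S$ and after a rotation, the hypersurface is the graph of a convex function. The extension operator is
\[
Ef(x)=\int e^{-2\pi i x\cdot z}f(z)\,d\sigma(z).
\]
A weight is a measurable function $w:\R^n\to[0,\infty)$, a 1-tube $T$ is the $(1/2)$-neighborhood of a line, and $w(T)=\int_Tw$.

The Mizohata-Takeuchi conjecture predicted that
\begin{equation}\label{mt}
\int_{|x|\le R}|Ef(x)|^2w(x)\,dx\lesssim R^\alpha\big(\sup_Tw(T)\big)\|f\|_{L^2(\sigma)}^2
\end{equation}
with $\alpha=0$. Cairo \cite{C} disproved it. Very recently, Cairo, Gottlieb Fenves, Kova\v c, Oliveira, Zakharov, and Zhang \cite{CGKOZZ} showed that a positive power of $R$ is lost on every smooth hypersurface that is curved somewhere. The problem is now to find out how much better than the trivial exponent $\alpha=1$ one can do.

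For convex hypersurfaces of nonvanishing Gaussian curvature, Carbery, Iliopoulou, and Wang \cite{CIW} proved (\ref{mt}) for all $\alpha>(n-1)/(n+1)$. Cairo and Zhang \cite{CZ} showed that this exponent is optimal among such hypersurfaces of class $C^2$. Kim and Wang \cite{KW} obtained the same exponent for the hyperbolic paraboloid in $\R^3$.

These upper bounds need curvature, which plays no part in the statement of (\ref{mt}). Shayya \cite{S} treated a class of flat convex curves, such as $(t,e^{-1/t^m})$, by damping $\sigma$ and replacing $|Ef|^2$ by $|Ef|^q$ with $q>4$. Our first theorem removes the curvature hypothesis from the $L^2$ estimate itself. It also has the stronger form associated with Stein's conjecture. For $z\in S$, let $\mathbb T_z$ be the set of 1-tubes parallel to the normal of $S$ at $z$.

\begin{thm}\label{mainone}
Suppose that $S$ is convex, or that $n=3$. Then for every $\ep>0$ there is a constant $C_\ep$ such that
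\begin{equation}\label{starone}
\int_{|x|\le R}|Ef(x)|^2w(x)\,dx\le C_\ep R^{\frac{n-1}{n+1}+\ep}\int|f(z)|^2\big(\sup_{T\in\mathbb T_z}w(T)\big)\,d\sigma(z)
\end{equation}
for all $R\ge1$, all $f\in L^2(\sigma)$, and all weights $w$.
\end{thm}

No finite type condition is imposed. When $\widehat\sigma$ decays, we also get global estimates of the kind studied in \cite{S}.

\begin{coro}\label{global}
Let $S$ be as in Theorem \ref{mainone}, and suppose $|\widehat\sigma(x)|\lesssim|x|^{-\beta}$ for some $\beta>0$. If $q>2+\frac{2(n-1)}{(n+1)\beta}$, then
\[
\int|Ef(x)|^qw(x)\,dx\lesssim\big(\sup_Tw(T)\big)\|f\|_{L^2(\sigma)}^q.
\]
\end{coro}

\begin{proof}
We use the standard level set argument. Assume that $w\in L^1$ and $\sup_Tw(T)=\|f\|_{L^2(\sigma)}=1$, and fix $\alpha>(n-1)/(n+1)$. Let $G=\{|Ef|>\lambda\}$ and $g=\chi_Gw\,\overline{Ef}/|Ef|$. Then $\lambda w(G)\le\|\widehat g\|_{L^2(\sigma)}$.

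Write $g=\sum g_Q$ according to a grid of cubes of side $R\ge1$. The dual form of (\ref{mt}) gives $\|\widehat{g_Q}\|_{L^2(\sigma)}^2\lesssim R^\alpha w(G\cap Q)$. We expand $\|\widehat g\|_{L^2(\sigma)}^2$, use this bound for pairs of equal or adjacent cubes, and use the decay of $\widehat\sigma$ for the other pairs. This gives
\[
\lambda^2w(G)^2\lesssim R^\alpha w(G)+R^{-\beta}w(G)^2.
\]
Taking $R$ to be a large multiple of $\lambda^{-2/\beta}$, we get $w(G)\lesssim\lambda^{-2-2\alpha/\beta}$. It remains to integrate against $\lambda^{q-1}$ over $0<\lambda\lesssim1$.
\end{proof}

In the plane the range is $q>2+2/(3\beta)$. The range in \cite[Theorem 1.2]{S} is $q>2/\beta$, although that theorem needs tubes in only one direction.

Theorem \ref{mainone} rests on a decoupling theorem. Let $d=n-1$, and let $B$ be the closed unit ball of $\R^d$. For a real function $\phi$ and a set $Y\subset\R^d$, put
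\[
N_\delta(\phi,Y)=\{(\xi,z_n):\xi\in Y,\ |z_n-\phi(\xi)|\le\delta\}.
\]
We call $Y$ \emph{$\delta$-flat} if $|\phi(\xi')-\phi(\xi)-\nabla\phi(\xi)\cdot(\xi'-\xi)|\le\delta$ for all $\xi,\xi'\in Y$. A function $F\in L^2$ has \emph{spectrum in} $\Omega$ if $\widehat F=0$ almost everywhere outside $\Omega$.

\begin{thm}\label{maintwo}
Let $\phi$ be smooth on a neighborhood of $2B$, and let $2\le p\le 2(n+1)/(n-1)$. Either let $s=p$ (the general case), or let $s=2$ and suppose that $\phi$ is convex on $2B$ (the convex case). For every $\ep>0$ there is a constant $C$ with the following property. For each $0<\delta\le1$, there is a finite cover of $B$ by nonempty open convex sets $\omega\subset2B$ which are $C\delta$-flat, satisfy $\sum_\omega\chi_\omega\le C\delta^{-\ep}$, and obey
\begin{equation}\label{startwo}
\Big\|\sum_\omega F_\omega\Big\|_p\le C\delta^{-\ep}\Big(\sum_\omega|\omega|^{1-s/2}\|F_\omega\|_p^s\Big)^{1/s}
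\end{equation}
whenever each $F_\omega$ has spectrum in $N_\delta(\phi,\omega)$.

If $\phi$ is a polynomial with $|\phi|\le1$ on $2B$, then $C$ depends only on $n$, $p$, $\ep$, and the degree.
\end{thm}

When the Gaussian curvature does not vanish, one can take $|\omega|\sim\delta^{d/2}$, and (\ref{startwo}) becomes the $\ell^2$ and $\ell^p$ theorems of Bourgain and Demeter \cite{BD1,BD2}. In particular, the range of $p$ is optimal.

The problem of removing the curvature hypothesis from those theorems goes back at least to Bourgain, Demeter, and Kemp \cite{BDK}. It was solved in the plane by Yang \cite{Y}, and in $\R^3$ by Li and Yang \cite{LY} and by Guth, Maldague, and Oh \cite{GMO}. For $n\ge4$, the results we know of concern special classes of hypersurfaces, as in \cite{GLZZ,LY2}.

Two questions are left open. Theorem \ref{mainone} does not cover non-convex hypersurfaces when $n\ge4$, because its proof needs $\ell^2$ decoupling. Also, we do not claim that its exponent is optimal for any individual smooth hypersurface.

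Section 2 collects the results that we quote and describes the method. Section 3 deduces Theorem \ref{mainone} from Theorem \ref{maintwo}, which is proved in Section 4.

\section{The background to Theorems \ref{mainone} and \ref{maintwo}}

\subsection{Known decoupling inequalities}

We use the Bourgain-Demeter theorems only for quadrics. The form below follows from the usual one by splitting into $O_A(1)$ subfamilies.

\begin{alphthm}[\cite{BD1,BD2}]\label{bd}
Let $H$ be a nonsingular symmetric $j\times j$ matrix, let $\phi(b)=\frac12b\cdot H^{-1}b$, and let $2\le p\le2(j+2)/j$. Either let $s=p$, or let $s=2$ and suppose that $H$ is positive definite. Let $A,K\ge1$, and let $b_i$ be $(AK)^{-1}$-separated points of $B(0,A)\subset\R^j$. If each $G_i$ has spectrum in $N_{A/K^2}(\phi,B(b_i,A/K))$, then for every $\ep>0$,
\[
\Big\|\sum_iG_i\Big\|_p^s\le C(H,A,p,\ep)\,K^{j(s/2-1)+\ep}\sum_i\|G_i\|_p^s .
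\]
\end{alphthm}

Inequalities of this type are invariant under invertible affine maps of frequency space. Since $s\le p$, Fubini's theorem and Minkowski's inequality show that they also persist when the spectra are replaced by their preimages under an affine surjection. We call this the \emph{cylinder principle}.

The next result is needed only for the case $n=3$ of Theorem \ref{mainone}. For $Y\subset\R^d$, let $\pi_Y$ be the Fourier projection onto $Y\times\R$.

\begin{alphthm}[\cite{GMO}]\label{gmo}
Let $\phi$ be smooth on $\R^2$, and let $\ep>0$. There is a constant $C$ such that, for each $0<\delta\le1$, there is a finite family of $C\delta$-flat parallelograms $\theta$ with $\sum\chi_\theta\le C\delta^{-\ep}$ almost everywhere and
\[
\|F\|_4^2\le C\delta^{-\ep}\sum_\theta\|\pi_\theta F\|_4^2
\]
for all $F$ with spectrum in $N_\delta(\phi,[-2,2]^2)$.
\end{alphthm}

\subsection{Polynomials}

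For a polynomial $P$ on $\R^d$ of degree at most $D$, put
\[
t(P)=\sup_{\xi\in2B}|P(\xi)-P(0)-\nabla P(0)\cdot\xi|.
\]
We call $P$ \emph{normalized} if $P(0)=0$, $\nabla P(0)=0$, and $t(P)=1$. The normalized polynomials form a compact set, and so do those among them that are convex on $2B$.

Suppose that $P$ is within $\delta$ of an affine function on a convex set $Y$. Equivalence of norms on spaces of polynomials gives two facts, with constants depending only on $d$ and $D$. First, by restricting to segments, $Y$ is $O(\delta)$-flat. Second, if $\Lambda$ is an affine map with $\Lambda(d^{-1}B)\subset Y$, then
\begin{equation}\label{john}
t(P\circ\Lambda)\lesssim\delta.
\end{equation}

\begin{lemma}\label{taylor}
Let $\phi$ be smooth near $2B$, let $\ep>0$, and let $D\ge2+1/\ep$. If $0<\delta\le1$ and $b$ is a ball of radius $\delta^\ep/2$ centered in $B$, then there is a polynomial $P$ of degree at most $D$ with $|\phi-P|+|\nabla\phi-\nabla P|\lesssim\delta$ on $2b$. If $\phi$ is convex on $2B$, then $P$ can be taken convex on $2b$.
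\end{lemma}

\begin{proof}
The Taylor polynomial of degree $D$ is within $O(\delta^{\ep(D-1)})=O(\delta)$ of $\phi$ in $C^2(2b)$. In the convex case, add a large multiple of $\delta|\xi|^2$.
\end{proof}

\subsection{Strategy}

We follow \cite{Y,LY} in reducing to polynomials and in treating the degenerate set separately. The difficulty in higher dimensions is to control the constants near that set, uniformly in the polynomial.

We avoid this difficulty by allowing each cell $\omega$ a loss of $|\omega|^{-\ep}$, measured by its own volume. Cells of unrelated sizes can then be used together, and any finite constant can be absorbed by making the affected cells smaller. For one fixed polynomial it is therefore enough to work locally on the strata of a stratification, starting with those of lowest dimension. Each stratum lies in a hypersurface whose second fundamental form has constant rank, and there the iteration of Pramanik and Seeger \cite{PS} applies. By compactness, finitely many of the resulting decompositions serve all normalized polynomials. We then iterate them, using the fact that volumes multiply under rescaling.

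The passage from decoupling to weighted estimates adapts the induction behind the refined decoupling theorem of Guth, Iosevich, Ou, and Wang \cite{GIOW}. That theorem was applied to (\ref{mt}) in \cite{CIW}; see also \cite{CLPY}.

\section{Proof of Theorem \ref{mainone}}

In this section we assume Theorem \ref{maintwo}. We take $p=2(n+1)/(n-1)$ and $r=(n+1)/2$, so that $2/p+1/r=1$. We fix $\ep>0$ and an integer $D\ge2+1/\ep$. A polynomial is \emph{admissible} if it has degree at most $D$ and, when $n\ne3$, is convex on $2B$.

\subsection{The one-step estimate}

\begin{lemma}\label{onestep}
For every $c>0$ there is an $L\ge1$ with the following property. Let $P$ be admissible and normalized, let $Y\subset B$ and $\delta\le1/L$, and let $F$ have spectrum in $N_\delta(P,Y)$. Then there are a number $\lambda\in[1/L,1/2]$, finitely many invertible affine maps $\Lambda_i$ with
\[
\Lambda_i(2B)\subset2B,\qquad t(P\circ\Lambda_i)\le\lambda,
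\]
and functions $F_i$ with spectra in $N_\delta(P,Y\cap\Lambda_i(B))$, such that
\[
\sum_i\|F_i\|_2^2\le\lambda^{-\ep/2}\|F\|_2^2,\qquad
\|F\psi\|_p^2\le c\lambda^{-\ep/2}\sum_i\|F_i\psi\|_p^2
\]
for every Schwartz function $\psi$ with spectrum in $B(0,1/L)$.
\end{lemma}

\begin{proof}
The statement survives an increase of $L$. By compactness, it suffices to fix an admissible normalized $P_0$ and treat all $P$ with $|P-P_0|<\kappa/4$ on $2B$, for some small $\kappa>0$. The implicit constants below may depend on $P_0$, but not on $\kappa$. We take $L$ large in terms of $\kappa$.

We first find convex sets $\omega$ such that $P_0$ is within $O(\kappa)$ of an affine function on each $\omega\cap B$, and Fourier projections $F_\omega$ of $F$ with spectra over $\omega$, such that
\begin{equation}\label{pre}
\sum_\omega\|F_\omega\|_2^2\lesssim\kappa^{-\ep/4}\|F\|_2^2,\qquad
\|F\psi\|_p^2\lesssim\kappa^{-\ep/4}\sum_\omega\|F_\omega\psi\|_p^2.
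\end{equation}

If $n\ne3$, apply the convex case of Theorem \ref{maintwo} to $P_0$ at scale $\kappa$. Partition $B$ into Borel sets $Y_\omega$ with $\overline{Y_\omega}\subset\omega$, and let $F_\omega=\pi_{Y_\omega}F$. For large $L$, the function $F_\omega\psi$ has spectrum in $N_\kappa(P_0,\omega)$, and (\ref{pre}) follows.

If $n=3$, then $p=4$, and we apply Theorem \ref{gmo} to $P_0$ at scale $\kappa$. Let $\theta^+$ be the $(2/L)$-neighborhood of $\theta$. For $a\in\R^2$ with $|a|\le\kappa^2$, the theorem applies to $e^{-2\pi i(a,0)\cdot x}F\psi$. Projections onto half-spaces are bounded on $L^4$, so
\[
\|F\psi\|_4^2\lesssim\kappa^{-\ep/4}\sum_\theta\|\pi_{\theta+a}(F\psi)\|_4^2
\lesssim\kappa^{-\ep/4}\sum_\theta\|(\pi_{\theta^++a}F)\psi\|_4^2 .
\]
For large $L$ we have $\sum|\theta^+\setminus\theta|\le\kappa^4$. The mean over $a$ of $\sum\chi_{\theta^++a}(\xi)$ is then $O(\kappa^{-\ep/4})$ for every $\xi$. By Plancherel's theorem, there is an $a$ for which $\omega=\theta^++a$ and $F_\omega=\pi_\omega F$ satisfy (\ref{pre}). Every point of $\omega$ is within $\kappa$ of $\theta$, so $P_0$ is within $O(\kappa)$ of one of its tangent planes on $\omega\cap B$.

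In either case, cut each $F_\omega$ into $O(1)$ pieces using a grid of cubes of diameter $1/(4d)$ in $\R^d$. This preserves (\ref{pre}). Each nonzero piece $F_i$ has spectrum over a convex body $Y_i\subset B$ of diameter at most $1/(4d)$, on which $P$ is within $O(\kappa)$ of an affine function. John's theorem gives $\Lambda_i$ with $\Lambda_i(d^{-1}B)\subset Y_i\subset\Lambda_i(B)$. Then $\Lambda_i(2B)\subset2B$, and $t(P\circ\Lambda_i)\le C\kappa$ by (\ref{john}). Put $\lambda=C\kappa$ and take $\kappa$ small.
\end{proof}

\subsection{The weighted estimate for polynomials}

Let $L$ be given by Lemma \ref{onestep}, for a value $c=c(n,D)$ to be chosen below. Given $P$, a nonempty set $Y\subset B$, and $\delta>0$, define
\[
[w]=\sup_T\Big(\frac1{|T|}\int_Tw^r\Big)^{1/r},
\]
where $T$ runs over all translates of the tubes
\begin{equation}\label{tubes}
\{(x',x_n):|x'+x_n\nabla P(\xi)|\le L,\ |x_n|\le1/\delta\},\qquad\xi\in Y.
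\end{equation}

\begin{prop}\label{weighted}
There is a constant $C_1=C_1(n,D,\ep)$ such that, if $P$ is admissible, $N\ge1$, $t(P)\le N\delta$, and $F$ has spectrum in $N_\delta(P,Y)$, then
\[
\int|F|^2w\le C_1N^\ep\,[w]\,\|F\|_2^2 .
\]
\end{prop}

\begin{proof}
We may assume $[w]<\infty$. The statement is invariant under adding an affine function to $P$, and under multiplying $P$ and $\delta$ by the same positive number.

Suppose first that $t(P)\le L\delta$. We may take $\delta=1$, $P(0)=0$, and $\nabla P(0)=0$. Then $F$ has spectrum in a ball of radius $O(L)$, and the tubes (\ref{tubes}) have slopes $O(L)$. With $Q$ running over the cubes of the unit grid,
\[
\int|F|^2w\le\Big(\sup_Q\int_Qw\Big)\sum_Q\sup_Q|F|^2\lesssim_L[w]\,\|F\|_2^2 .
\]
This determines $C_1$.

We now use induction on $\lceil\log_2N\rceil$ and assume $t(P)>L\delta$. We may take $P$ normalized, so that $1/N\le\delta<1/L$. In the rest of the proof, the implicit constants depend only on $n$ and $D$.

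Apply Lemma \ref{onestep}, and tile $\R^n$ by cubes $Q$ of side $L$ with centers $x_Q$. Let $\psi_Q(x)=\psi((x-x_Q)/L)$, where $\psi$ is a fixed Schwartz function with spectrum in the unit ball and $|\psi|\ge1$ on $[-1/2,1/2]^n$. By H\"older's inequality,
\[
\int_Q|F|^2w\le c\lambda^{-\ep/2}\sum_i\|w\|_{L^r(Q)}\|F_i\psi_Q\|_p^2 .
\]
By duality, the $i$th term of the sum equals $\int|F_i\psi_Q|^2w_{i,Q}$ for some $w_{i,Q}\ge0$ with $\|w_{i,Q}\|_r=\|w\|_{L^r(Q)}$. Putting $w_i=\sum_Q|\psi_Q|^2w_{i,Q}$, we obtain
\begin{equation}\label{step}
\int|F|^2w\le c\lambda^{-\ep/2}\sum_i\int|F_i|^2w_i .
\end{equation}

Let $T$ be a translate of a tube (\ref{tubes}). Since $|\nabla P|\lesssim1$ on $B$ and $1/\delta>L$, it contains a ball of radius $\gtrsim L$. The cubes within distance $2^kL$ of $T$ are therefore covered by $O(2^{kn})$ translates of $T$. Since $\sum_Q|\psi_Q|^2\lesssim1$, Jensen's inequality and the decay of $\psi$ give
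\[
\int_Tw_i^r\lesssim\sum_Q\big(\sup_T|\psi_Q|^2\big)\int_Qw^r\lesssim|T|\,[w]^r .
\]
Thus $[w_i]\lesssim[w]$.

Let $J_i$ be the linear part of $\Lambda_i$. Its norm is at most $1$, because $\Lambda_i(2B)\subset2B$. After a modulation and the change of variables $(x',x_n)\mapsto(J_i^{\top}x',x_n)$, the function $F_i$ has spectrum in $N_\delta(P\circ\Lambda_i,B\cap\Lambda_i^{-1}Y)$. The polynomial $P\circ\Lambda_i$ is admissible, $t(P\circ\Lambda_i)\le\lambda N\delta$, and $1\le\lambda N\le N/2$. So the induction hypothesis applies to each nonzero $F_i$.

In the original variables, the tubes of the new problem are translates of
\[
\{|J_i^{\top}(x'+x_n\nabla P(\xi))|\le L,\ |x_n|\le1/\delta\},\qquad\xi\in Y\cap\Lambda_i(B).
\]
They have the same directions and lengths as tubes (\ref{tubes}), and larger convex cross-sections. The averages of $w_i^r$ over them are therefore $\lesssim[w_i]^r$. Hence
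\[
\int|F_i|^2w_i\le C_0C_1(\lambda N)^\ep\,[w]\,\|F_i\|_2^2,
\]
where $C_0=C_0(n,D)$ does not depend on $L$. We insert this in (\ref{step}) and use $\sum\|F_i\|_2^2\le\lambda^{-\ep/2}\|F\|_2^2$. The choice $c=1/C_0$ closes the induction.
\end{proof}

\subsection{The Mizohata-Takeuchi estimate (\ref{starone})}

We may assume that $R\ge2$ and that $w$ is nonzero, integrable, and supported in $B(0,R)$. The function $z\mapsto\sup_{T\in\mathbb T_z}w(T)$ is lower semicontinuous, and its values lie between $cR^{1-n}\|w\|_1$ and $\|w\|_1$. We split $f$ into $O(\log R)$ pieces according to its dyadic size. It then suffices to prove
\[
\int|Ef|^2w\lesssim R^{1-1/r+O(\ep)}\|f\|_{L^2(\sigma)}^2
\]
under the assumption that $w(T)\le1$ whenever $T\in\mathbb T_z$ and $f(z)\ne0$. Note that $1-1/r=(n-1)/(n+1)$.

After a finite decomposition, a rigid motion, and a dilation, $f$ lives on the graph over $B$ of a function $\phi$ that is smooth near $2B$, and convex if $n\ne3$. At a further cost of $R^{O(\ep)}$, the set where $f\ne0$ projects to a nonempty subset $Y$ of one ball $b$ of radius $R^{-\ep}/2$ centered in $B$.

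Let $F(x)=\overline{Ef(x)}\,\gamma(x_n/R)$, where $\gamma$ is a Schwartz function with spectrum in $[-1,1]$ and $|\gamma|\ge1$ on $[-1,1]$. By Plancherel's theorem, $\|F\|_2^2\lesssim R\|f\|_{L^2(\sigma)}^2$. The spectrum of $F$ lies in $N_{C/R}(P,Y)$, where $P$ is the polynomial of Lemma \ref{taylor} with $\delta=1/R$.

Since this spectrum lies in a fixed ball, $\int|F|^2w\lesssim\int|F|^2w'$, where $w'=w*(1+|\cdot|)^{-n-1}$. We have $w'\lesssim1$, and $w'(T)\lesssim1$ for all the 1-tubes above. Hence $\int_T(w')^r\lesssim1$ for those tubes.

Rescale $b$ to $B$ and apply Proposition \ref{weighted} with $N\sim R$. In the present variables, its tubes $T$ have radius at least $1$ and length $\sim R$. Their directions are within $O(1/R)$ of normals to $S$ at points where $f\ne0$. Each is therefore covered by $O(|T|/R)$ of our 1-tubes, so $[w']\lesssim R^{-1/r}$. We conclude that
\[
\int|Ef|^2w\lesssim\int|F|^2w'\lesssim R^{\ep}R^{-1/r}R\,\|f\|_{L^2(\sigma)}^2 .
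\]
Since $\ep$ is arbitrary, this proves (\ref{starone}).

\section{Proof of Theorem \ref{maintwo}}

In this section $2\le p\le2(d+2)/d$ and $\ep>0$ are fixed. We take $s=p$ in the general case and $s=2$ in the convex case. Volume in $\R^d$ is normalized so that $|B|=1$.

\subsection{The constant-rank estimate}

The next lemma decouples the envelope of a family of hyperplanes $\{z:g(u,z)=0\}$.

\begin{lemma}\label{envelope}
Let $0\le j\le d$ and $z_0\in\R^n$. Let $g(u,z)$ be smooth in $u$ near $0\in\R^j$ and affine in $z\in\R^n$. Suppose that the vectors $\nabla_zg,\nabla_z\partial_{u_1}g,\dots,\nabla_z\partial_{u_j}g$ are linearly independent at $u=0$. Suppose also that $H=\nabla_u^2g(0,z_0)$ is nonsingular, and positive definite in the convex case.

Then there are a cube $U$ centered at $0$ and a ball $V$ centered at $z_0$ with the following property. Put
\[
\tau(u,h)=\{z\in V:|g(u,z)|\le h^2,\ |\nabla_ug(u,z)|\le h\}.
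\]
For every $A\ge1$ and all small $h$, the sets $\tau(u,Ah)$, $u\in U\cap h\Z^j$, have bounded overlap, and
\begin{equation}\label{env}
\Big\|\sum_uF_u\Big\|_p^s\lesssim h^{-j(s/2-1)-\ep/2}\sum_u\|F_u\|_p^s
\end{equation}
whenever each $F_u$ has spectrum in $\tau(u,Ah)$. The constants do not depend on $h$.
\end{lemma}

\begin{proof}
If $j=0$, there is only one set and nothing to prove. Otherwise let $K$ be a large integer. Choose $U$ and $V$ so that the linear independence holds on $U$ and $\|\nabla_u^2g-H\|\le K^{-2}$ on $U\times V$.

If $\tau(u,Ah)$ meets $\tau(u',Ah)$, then $|H(u-u')|\le2Ah+K^{-2}|u-u'|$. Hence $|u-u'|\lesssim h$, which gives the bounded overlap.

For a cube $Q\subset U$, put $F_Q=\sum_{u\in Q}F_u$. Suppose that $Q$ has center $u_Q$ and side $\rho\ge KAh$, and partition it into $K^j$ equal cubes $Q'$. Define
\[
a(z)=g(u_Q,z),\qquad b(z)=\nabla_ug(u_Q,z).
\]
The function $F_{Q'}$ has spectrum in the union of the sets $\tau(u,\rho/K)$, $u\in Q'$. Let $z$ lie in one of them, and write $e=u_Q-u$ and $b_0=\nabla_ug(u,z)$. Then $|e|\lesssim\rho$ and $|b_0|\le\rho/K$. Taylor expansion at $u$ gives
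\[
b(z)=b_0+He+O(\rho K^{-2}),\qquad a(z)=b_0\cdot e+\tfrac12e\cdot He+O(\rho^2K^{-2}).
\]
Consequently
\[
a(z)=\tfrac12b(z)\cdot H^{-1}b(z)+O(\rho^2K^{-2}),\qquad b(z)=H(u_Q-u_{Q'})+O(\rho/K),
\]
with constants depending only on $H$.

The map $z\mapsto(b(z)/\rho,a(z)/\rho^2)$ is an affine surjection onto $\R^{j+1}$. We apply Theorem \ref{bd} with $\ep/4$ and the cylinder principle. If $K$ is large enough to absorb the constant, we get
\[
\|F_Q\|_p^s\le K^{j(s/2-1)+\ep/2}\sum_{Q'}\|F_{Q'}\|_p^s .
\]
Iterate this, starting from $U$, until the side is less than $KAh$. Each final cube contains $O(1)$ points of $h\Z^j$, and (\ref{env}) follows.
\end{proof}

\subsection{The estimate for a single polynomial}

Let $P$ be a normalized polynomial, convex on $2B$ in the convex case. Let $Z\subset B$ be compact and let $c>0$. A \emph{$c$-splitting} of $Z$ consists of a number $\eta>0$ and a finite family of open ellipsoids $\omega$ covering $Z$, with centers in $B$ and semi-axes at most $1/4$, such that
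\[
\sum_\omega|\omega|^\ep\chi_{2\omega}\le c
\qquad\text{and}\qquad
\Big\|\sum_\omega F_\omega\Big\|_p\le c\Big(\sum_\omega|\omega|^{1-s/2-\ep}\|F_\omega\|_p^s\Big)^{1/s}
\]
whenever each $F_\omega$ has spectrum in $N_\eta(P,2\omega)$. Here $2\omega$ is the concentric double of $\omega$, which lies in $\frac32B$. By the triangle inequality, a $c$-splitting of $Z$ and a $c'$-splitting of $Z'$ combine into a $(c+c')$-splitting of $Z\cup Z'$.

\begin{prop}\label{single}
Every compact semialgebraic set $Z\subset B$ has a $c$-splitting for every $c>0$.
\end{prop}

\begin{proof}
We use induction on $m=\dim Z$, starting with the empty set.

\emph{Step 1: Reduction to a local statement.} A semialgebraic set is a finite union of smooth semialgebraic manifolds, and the frontier of a nonempty semialgebraic set has smaller dimension than the set \cite[Chapter 2]{BCR}. So there is a compact semialgebraic set $Z'\subset Z$ with $\dim Z'<m$ such that $M=Z\setminus Z'$ is a smooth $m$-dimensional submanifold. After enlarging $Z'$, the following semialgebraic functions are locally constant on $M$:
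\begin{itemize}
\item the rank of the map $\nabla P|_M$;
\item for each set $I$ of $m$ indices and each $k\notin I$, the rank of the Hessian of $\xi_k$ as a function of $\xi_I$ on $M$ (defined to be $-1$ where $\xi_I$ is not a local coordinate system).
\end{itemize}

We claim that each $\xi_0\in M$ has a compact neighborhood in $M$ with a $c$-splitting for every $c$. This suffices. Indeed, take a $(c/2)$-splitting of $Z'$. The part of $Z$ that it does not cover is a compact subset of $M$, and so is covered by some finite number $N$ of these neighborhoods. Take a $c/(2N)$-splitting of each.

\emph{Step 2: The claim in the convex case, and in the general case when $m=d$.} Let $j$ be the rank of $\nabla P|_M$ near $\xi_0$. The constant rank theorem gives a local parametrization $\xi(u,y)$ of $M$, defined on a product of balls in $\R^j\times\R^{m-j}$, with
\[
\xi(0,0)=\xi_0,\qquad\nabla P(\xi(u,y))=v(u),
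\]
where $v$ is an immersion. The affine function
\[
\ell_u(\xi)=P(\xi(u,y))+v(u)\cdot(\xi-\xi(u,y))
\]
does not depend on $y$, since its $y$-derivatives vanish. For $z=(\xi,z_n)$, let $g(u,z)=z_n-\ell_u(\xi)$. For every $y$,
\begin{equation}\label{dg}
\partial_{u_a}g(u,z)=-\partial_av(u)\cdot(\xi-\xi(u,y)).
\end{equation}

We check the hypotheses of Lemma \ref{envelope} at $z_0=(\xi_0,P(\xi_0))$. The vectors $(-v,1)$ and $(-\partial_av,0)$, $1\le a\le j$, are independent. Differentiating (\ref{dg}) gives
\[
H_{ab}=\partial_{u_a}\xi\cdot\nabla^2P(\xi_0)\,\partial_{u_b}\xi .
\]
Since $v$ is an immersion, the span of the vectors $\partial_{u_a}\xi$ meets the kernel of $\nabla^2P(\xi_0)$ only at $0$. In the convex case, $H$ is therefore positive definite. If $m=d$, this span is a complement of the kernel, so $H$ is nonsingular.

Let $\Pi_u$ be the affine span of the fiber $\{\xi(u,y)\}_y$. By (\ref{dg}), $\nabla_ug(u,\cdot)$ vanishes over $\Pi_u$. We also have
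\begin{equation}\label{contact}
P=\ell_u\quad\text{and}\quad\nabla P=v(u)\qquad\text{on }\Pi_u .
\end{equation}
Since these are polynomial identities, it is enough to verify them on a set with nonempty interior in $\Pi_u$. In the convex case, $P-\ell_u$ is convex and nonnegative on $2B$ and vanishes on the fiber. So it vanishes, together with its gradient, on the convex hull of the fiber. If $m=d$, the fiber has dimension $d-j$, and $\dim\Pi_u\le d-j$ by (\ref{dg}). So the fiber itself is open in $\Pi_u$. This proves (\ref{contact}).

Because $P$ is not affine, (\ref{dg}) and (\ref{contact}) show that $\Pi_u$ has codimension at least $\max(j,1)$.

Fix a small $\rho\le1/4$, then $\rho'$ much smaller than $\rho$, and a large $A$. For small $h$ and $u\in h\Z^j$ with $|u|\le\rho'$, define
\[
\omega_u=\Big\{\xi:\frac{|\xi-\xi(u,0)|^2}{\rho^2}+\frac{\operatorname{dist}(\xi,\Pi_u)^2}{(Ah)^2}<1\Big\}.
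\]
These ellipsoids cover the neighborhood $\{\xi(u',y):|u'|,|y|\le\rho'\}$, which does not depend on $h$. Indeed, $\xi(u',y)=\xi(u,y)+O(h)$ when $|u'-u|\lesssim h$.

On $2\omega_u$ we have $|P-\ell_u|\lesssim h^2$ by (\ref{contact}), and $|\nabla_ug|\lesssim h$. As $\rho$ is small, it follows that
\[
N_{h^2}(P,2\omega_u)\subset\tau(u,A'h)
\]
for some $A'$ independent of $h$. Moreover $|\omega_u|\lesssim h^{\max(j,1)}$, so that
\[
|\omega_u|^\ep\lesssim h^\ep,\qquad h^{-j(s/2-1)-\ep/2}\lesssim h^{\ep/2}|\omega_u|^{1-s/2-\ep}.
\]
By Lemma \ref{envelope}, the $\omega_u$ form an $O(h^{\ep/(2s)})$-splitting. Taking $h$ small proves the claim.

\emph{Step 3: The claim in the general case when $m<d$.} Near $\xi_0$, choose $I$ so that $\xi_I$ is a coordinate system on $M$, and choose $k\notin I$. Then $\xi_k=\varphi(\xi_I)$ on $M$, where $\nabla^2\varphi$ has constant rank $j$.

Construct the coordinates $(u,y)$ and the functions $\ell_u$ as at the start of Step 2, now for the function $\varphi$ on an open subset of $\R^m$. Let $\xi(u,y)$ be the corresponding point of $M$, and put
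\[
g(u,z)=\xi_k-\ell_u(\xi_I).
\]
The same computation shows that Lemma \ref{envelope} applies at $z_0=(\xi_0,P(\xi_0))$. This $g$ does not depend on $z_n$, so we write it as $g(u,\xi)$. Both $g$ and $\nabla_ug$ vanish at $(u,\xi(u,y))$. By Taylor expansion in $u$,
\[
|g(u,\xi(u',y))|\lesssim h^2,\qquad|\nabla_ug(u,\xi(u',y))|\lesssim h\qquad\text{if }|u-u'|\lesssim h .
\]
With $\rho$, $\rho'$, $A$, and $u$ as before, the ellipsoids
\[
\omega_u=\Big\{\xi:\frac{|\xi-\xi(u,0)|^2}{\rho^2}+\frac{|\nabla_ug(u,\xi)|^2}{(Ah)^2}+\frac{g(u,\xi)^2}{(Ah)^4}<1\Big\}
\]
therefore cover a fixed neighborhood of $\xi_0$ in $M$. They satisfy $|\omega_u|\lesssim h^{j+2}$ and $N_{h^2}(P,2\omega_u)\subset\tau(u,2Ah)$. We conclude as in Step 2.
\end{proof}

\begin{coro}\label{uniform}
For every $D$ there is an $\eta>0$ with the following property. For each normalized polynomial of degree at most $D$, convex on $2B$ in the convex case, the ball $B$ has a $1$-splitting with this $\eta$ in which all semi-axes are at least $\eta$.
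\end{coro}

\begin{proof}
A $1$-splitting for $P_0$ with parameter $\eta_0$ is also a $1$-splitting, with parameter $\eta_0/2$, for every $P$ with $|P-P_0|<\eta_0/2$ on $2B$. By Proposition \ref{single} and compactness, finitely many splittings serve all the polynomials.
\end{proof}

\subsection{The decoupling estimate (\ref{startwo})}

We first prove Theorem \ref{maintwo} for a polynomial $P$ of degree at most $D$ with $|P|\le1$ on $2B$. We show in addition that the cells can be taken inside $\frac32B$. We use induction on $d$, and the constants depend only on $d$, $p$, $D$, and $\ep$.

Let $\eta$ be as in Corollary \ref{uniform}. If $\delta\gtrsim1$ or $t(P)<\delta/\eta$, the interior of $\frac32B$ serves as the only cell. Otherwise we build a tree of ellipsoids, whose root is the interior of $B$.

Let $\omega$ be a vertex, and let $\Lambda$ be an affine map from the interior of $B$ onto $\omega$. We call $\omega$ a leaf if $t(P\circ\Lambda)<\delta/\eta$, or if its shortest semi-axis is at most $\delta$. If $\omega$ is not a leaf, we normalize $P\circ\Lambda$ by subtracting an affine function and dividing by $t(P\circ\Lambda)$. This turns the thickness $\delta$ into a thickness of at most $\eta$. The children of $\omega$ are the images under $\Lambda$ of the ellipsoids given by Corollary \ref{uniform}. Every child $\omega'$ satisfies $2\omega'\subset\frac32\omega$. In particular, in the convex case all the rescaled polynomials are convex on $2B$.

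The longest semi-axis shrinks by a factor of at least $4$ in each generation, so the tree is finite. The leaves cover $B$, and their doubles lie in $\frac32B$. Their semi-axes are at least $\eta\delta$, so $|\omega|^{-\ep}\lesssim\delta^{-d\ep}$. Relative volumes multiply along the branches, and each splitting has constant $1$. Summing over the leaves, we therefore have
\begin{equation}\label{leaves}
\sum_\omega\chi_{2\omega}\lesssim\delta^{-d\ep},\qquad
\Big\|\sum_\omega F_\omega\Big\|_p^s\lesssim\delta^{-d\ep}\sum_\omega|\omega|^{1-s/2}\|F_\omega\|_p^s
\end{equation}
whenever each $F_\omega$ has spectrum in $N_\delta(P,2\omega)$.

A leaf of the first kind is $O(\delta)$-flat, and we keep it. For any other leaf, choose $\Lambda$ so that the last coordinate axis is sent to the shortest axis of $\omega$. Since $|\nabla P|\lesssim1$ on $2B$,
\[
P\circ\Lambda(\xi',\xi_d)=P\circ\Lambda(\xi',0)+O(\delta)\qquad\text{on }2B .
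\]
If $d=1$, the leaf is $O(\delta)$-flat and we keep it. If $d\ge2$, we apply the induction hypothesis to $P\circ\Lambda(\cdot,0)$ at scale $O(\delta)$, with the same $p$. This gives cells $\omega'\subset\R^{d-1}$, and we replace $\omega$ by the sets $\Lambda(\omega'\times(-1,1))$.

These sets are open, convex, and $O(\delta)$-flat. They cover $\omega$, they have volume comparable to $|\omega||\omega'|$, and they lie in $2\omega$ because $(3/2)^2+1<4$. The induction hypothesis, the cylinder principle, and (\ref{leaves}) now give the overlap bound and (\ref{startwo}), with $O(\ep)$ in place of $\ep$. This settles the polynomial case.

Finally, let $\phi$ be smooth. Cover $B$ by $O(\delta^{-d\ep})$ balls $b$ of radius $\delta^\ep/2$ centered in $B$, and let $P_b$ be the polynomials of Lemma \ref{taylor}. For $\omega\subset2b$, we have $N_\delta(\phi,\omega)\subset N_{C\delta}(P_b,\omega)$, and $\omega$ is $O(\delta)$-flat for $\phi$ if it is $O(\delta)$-flat for $P_b$.

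We rescale each $b$ to $B$, divide $P_b$ by a constant, and apply the polynomial case. Undoing the rescaling can only increase the factors $|\omega|^{1-s/2}$. The triangle inequality over the balls $b$ costs $\delta^{-O(\ep)}$. Since $\ep$ is arbitrary, Theorem \ref{maintwo} is proved.

\end{document}
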